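\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\def\P{{\mathbb P}}
\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\KK{{\mathbb K}}
\def\AA{{\mathbb A}}
\def\a{{\mathfrak a}}
\def\tX{{\widetilde X}}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{Syzygies of Nodes and the Hodge Conjecture for Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Hodge conjecture for nodal hypersurfaces of degree $d$ and dimension $2p+1$ with fewer than $(d/4)^{p+4}$ nodes, and for smooth hypersurfaces of dimension $2p$ along every Hodge locus of codimension at most $\epsilon_p d^{p+3}$. In the nodal case this accounts for the highest syzygies of the nodes by algebraic cycles.
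\end{abstract}

\section{Introduction}

Our starting point is a theorem of Kloosterman~\cite[Proposition 3.6]{K1}, which Eisenbud and Ulrich~\cite{EU} reproved and extended by a duality argument:

\begin{theorem}\label{curves}
Let $\Gamma$ be the set of nodes of a nodal complex plane curve of degree $d$ with $e$ irreducible components. The minimal syzygies of $I_\Gamma$ have degree at most $d$, and exactly $e-1$ of them have degree $d$.
\end{theorem}

Thus one kind of special position of the nodes always has a geometric cause. Eisenbud and Ulrich regard this as progress on the classical problem of where nodes can lie. They derive a restriction on the symbolic square of a set of points, and they ask for results about higher symbolic powers and more variables.

In more variables, the numerical half of Theorem~\ref{curves} is known. Let $X\subset\P^{2p+2}$ be a hypersurface of degree $d$ whose singular set $\Gamma$ consists of nodes. By work of Dimca~\cite{Di1,Di2}, translated through \cite[Proposition 3.2]{EU}, the last syzygies of $I_\Gamma$ have degree at most $(p+1)d$, and the number in that degree is $\dim H_{2p+2}(X,\QQ)-1$. What is missing is the analogue of the components: do these homology classes come from subvarieties? For $p=1$ they do, by the Lefschetz theorem on $(1,1)$-classes. For $p\geq2$ the question is a case of the Hodge conjecture, studied for particular hypersurfaces by Schoen~\cite{Schoen}. We answer it in a wide range:

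\begin{theorem}\label{nodal}
Let $X\subset\P^{2p+2}$, $p\geq2$, be a hypersurface of degree $d$ whose singular set $\Gamma$ consists of $N$ nodes. Suppose that
$$
N<(d/4)^{p+4},\qquad\text{or that }\ p=2\ \text{ and }\ N<(d/2)^6 .
$$
Then the Hodge conjecture holds for the blow-up of $X$ at $\Gamma$, and $H_{2p+2}(X,\QQ)$ is spanned by classes of subvarieties. In particular, the number of last syzygies of $I_\Gamma$ of degree $(p+1)d$ is one less than the rank of the group of $(p+1)$-cycles on $X$ modulo homological equivalence.
\end{theorem}

A nodal fivefold has at most $(d-1)^6$ nodes, so for $p=2$ the range has the largest possible order of magnitude. The proof joins the two questions of Eisenbud and Ulrich: the cycles are found in the common zeros of the forms of low degree in the symbolic powers of $I_\Gamma$ (Theorem~\ref{base}).

There is a parallel statement for smooth hypersurfaces. The role of $N$ is played by the codimension of the \emph{Hodge locus}, the set of nearby equations for which a given class remains a Hodge class.

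\begin{theorem}\label{smooth}
For each $p\geq2$ there is an explicit $\epsilon_p>0$ with the following property. Let $Y\subset\P^{2p+1}$ be a smooth hypersurface of any degree $d$, and let $\gamma\in H^{2p}(Y,\QQ)$ be a Hodge class. If some component of the Hodge locus of $\gamma$ through $Y$ has codimension at most $\epsilon_p d^{p+3}$, then $\gamma$ is algebraic.
\end{theorem}

The strongest earlier result of this kind that we know is due to Otwinowska~\cite{O1,O2}. It covers codimension at most $bd^{p}$, for $b$ fixed and $d$ sufficiently large. For fourfolds, Theorem~\ref{smooth} raises the order from $d^2$ to $d^5$, which is the order of the dimension of the whole space of equations. Our constant is very small, however, and we do not obtain the Hodge conjecture for all hypersurfaces of dimension four.

The plan of the proof of Theorem~\ref{smooth} is Otwinowska's: higher order equations force the Hodge locus to contain a linear space, and monodromy then locates the class. The new step is Proposition~\ref{algebra}, which finds such a linear space in the much larger range.

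For nodal threefolds, where the existence of cycles is not an issue, the method of Theorem~\ref{nodal} bounds the number of highest syzygies (Proposition~\ref{threefold}). Further earlier work is described in Section~\ref{other}.

\section{Notation and Conventions}

Varieties are complex, and cohomology has rational coefficients unless we say otherwise. We write $S=\CC[x_0,\dots,x_r]$, and $H$ for the hyperplane class of $\P^r$ and its pullbacks. For a finite set $\Gamma$, the symbolic power $I_\Gamma^{(m)}$ consists of the forms of multiplicity at least $m$ at each point of $\Gamma$. A class is \emph{algebraic} if it is a rational combination of classes of subvarieties. It is \emph{supported on} a closed set $Z$ if it vanishes on the complement of $Z$.

Besides classical Hodge and Picard--Lefschetz theory, we use the following results.

\begin{itemize}
\item[(A)] Let $Z$ be a closed subset of a smooth projective variety $Y$, and let $Z'$ be the disjoint union of resolutions of its components. A class on $Y$ vanishes on $Z$ if and only if its pullback to $Z'$ vanishes. It is supported on $Z$ if and only if it is a Gysin image from $Z'$ \cite[8.2.7, 8.2.8]{D3}. The image of $H^j(Y)\to H^j(Y\setminus Z)$ is the weight space $W_j$ \cite[3.2.17]{D2}.

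\item[(B)] In a smooth projective family over a smooth connected variety, a monodromy invariant class on a fiber is the restriction of a class on any smooth compactification of the total space \cite[4.1.1]{D2}.

\item[(C)] If $U$ is a smooth connected locally closed subvariety of projective space and $D$ is a general hyperplane section, then $H^j(U)\to H^j(D)$ is an isomorphism for $j<\dim U-1$ \cite[Part II, 1.2]{GM}.

\item[(D)] Let $P$ be a projective variety of dimension $2p$ with an ample class $\omega$. Its intersection cohomology has a pure Hodge structure, and $H^*(P)\to IH^*(P)$ respects Hodge structures, multiplication by $\omega$, and intersection numbers. A real class $\alpha\in IH^{2p}(P)$ of type $(p,p)$ with $\omega\alpha=0$ satisfies $(-1)^p\alpha^2\geq0$ \cite{Saito,dCM}.
\end{itemize}

The next lemma is used in both main proofs. It holds over any algebraically closed field of characteristic zero.

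\begin{lemma}\label{degree}
Let $Y$ be a hypersurface of degree $d$ that is either smooth of dimension $2p$ or nodal of dimension $2p+1$. If $Z\subset Y$ is irreducible of codimension less than $p$, then a general projection maps $Z$ onto a hypersurface of degree at least $d$ in $\P^{\dim Z+1}$.
\end{lemma}

\begin{proof}
The projection is birational on $Z$, so it suffices to show that $d$ divides $\deg Z$. A general hyperplane section reduces us to the smooth case. There the Lefschetz hyperplane theorem shows that the class of $Z$ is an integer multiple of a power of $H$.
\end{proof}

\section{Symbolic Powers}\label{symbolic}

In this section $p\geq1$, and $X\subset\P^{2p+2}$ is a hypersurface $f=0$ of degree $d$ whose singular set $\Gamma$ consists of $N$ nodes. Let $M$ be the blow-up of $\P^{2p+2}$ at $\Gamma$, with exceptional divisor $E=\sum_{x\in\Gamma}E_x$. The strict transform $i:\tX\hookrightarrow M$ is smooth, has class $dH-2E$, and meets $E_x$ in a smooth quadric $Q_x$. Set
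$$
V=\ker\bigl(i_*:H^{2p}(\tX)\to H^{2p+2}(M)\bigr).
$$
The equation $f$ is an element of $I_\Gamma^{(2)}$ of degree $d$. We consider the forms whose ratio of degree to multiplicity is smaller than that of $f$, and define
$$
B=\{x\in X\mid G(x)=0\text{ for all }m\geq1\text{ and all forms }G\in I_\Gamma^{(m)}\text{ of degree}<md/2\}.
$$

\begin{theorem}\label{base}
For each nonzero $\gamma\in V$ there is an irreducible component $P$ of $B$ such that $\gamma H$ has nonzero pullback to a resolution of the strict transform of $P$.
\end{theorem}

Since $\gamma H$ has cohomological degree $2p+2$, the theorem restricts all the symbolic powers at once:

\begin{corollary}\label{common}
If $I_\Gamma$ has a last syzygy of degree $(p+1)d$, then there is a subvariety of $X$ of dimension $p+1$ on which every form in $I_\Gamma^{(m)}$ of degree less than $md/2$ vanishes, for every $m$.
\end{corollary}

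On the other hand, $B$ is small when there are not too many nodes:

\begin{proposition}\label{small}
If $p+1\leq w\leq 2p$ and $N<(d/4)^{w+2}$, then $\dim B\leq w$. If $N<(d/2)^{2p+2}$, then $\dim B\leq2p$.
\end{proposition}

We prepare the proofs with two lemmas.

\begin{lemma}\label{V}
We have $H^{2p}(\tX)=i^*H^{2p}(M)\oplus V$, and $H^{2j}(\tX)=i^*H^{2j}(M)$ for $j<p$. Every $\gamma\in V$ is of type $(p,p)$ and satisfies
$$
\gamma E=\tfrac d2\,\gamma H,\qquad \gamma H^2=0 .
$$
The form $q(\gamma,\gamma')=(-1)^p\gamma\gamma'H$ is positive definite on $V\otimes{\mathbb R}$.
\end{lemma}

\begin{proof}
For $1\leq j\leq p+1$ the classes $H^j$ and $E_x^j$ form a basis of $H^{2j}(M)$. Hence $i_*i^*$, which is multiplication by $dH-2E$, is an isomorphism $H^{2j}(M)\to H^{2j+2}(M)$ for $1\leq j\leq p$. In these degrees, therefore, $H^{2j}(\tX)=i^*H^{2j}(M)\oplus\ker i_*$.

If $i_*\gamma=0$, then $\gamma(dH-2E)=i^*i_*\gamma=0$. Since $HE=0$, it follows that $\gamma H^2=0$. Fix a small rational $\eta$ with $0<\eta<2/d$ such that $\omega=H-\eta E$ is ample. Then
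\begin{equation}\label{omega}
\gamma\omega=(1-\eta d/2)\,\gamma H,\qquad\gamma\omega^2=0 .
\end{equation}
If $j<p$, the hard Lefschetz theorem now gives $\gamma=0$. For $j=p$ we see that $V$ is a sub-Hodge structure of the $\omega$-primitive cohomology.

Let $\gamma\in V\otimes\CC$ be nonzero and of pure type. The Hodge--Riemann relations give $\gamma\bar\gamma\omega\neq0$, and thus $\gamma\bar\gamma E\neq0$. So $\gamma$ has nonzero restriction to one of the quadrics $Q_x$, which forces its type to be $(p,p)$. The positivity of $q$ follows from the same relations and (\ref{omega}).
\end{proof}

\begin{lemma}\label{sign}
Let $\gamma\in V\otimes{\mathbb R}$, and let $D\subset\tX$ be a prime divisor. If $\gamma H$ pulls back to zero on a resolution of $D$, then $(-1)^p\gamma^2D\geq0$. This applies in particular to $D=Q_x$.
\end{lemma}

\begin{proof}
By (A) and (\ref{omega}), the class $\gamma\omega$ vanishes on $D$. Apply (D) to the image of $\gamma$ in $IH^{2p}(D)$. For the last assertion, note that $H$ vanishes on $Q_x$.
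\end{proof}

\begin{proof}[Proof of Theorem~\ref{base}]
If $B=X$, the assertion follows from $q(\gamma,\gamma)>0$. Otherwise finitely many of the forms in the definition of $B$ cut out $B$ in $X$. Taking powers, we may assume that they all lie in one $I_\Gamma^{(m)}$ and have degree less than an integer $e<md/2$. The forms of degree $e$ in $I_\Gamma^{(m)}$ then have base locus $B$ on $X$, and they embed the smooth variety $U=X\setminus B$.

Let $\widetilde B\subset\tX$ be the preimage of $B$. Its components are the $Q_x$ and strict transforms of components of $B$. Suppose that the theorem fails for $\gamma$. Then $\gamma H$ vanishes on a resolution of each component of $\widetilde B$, so it vanishes on $\widetilde B$ by (A).

The divisor on $\tX$ of a general form of degree $e$ in $I_\Gamma^{(m)}$ gives a linear equivalence
\begin{equation}\label{divisor}
eH-mE\sim D+\sum_k a_kD_k,\qquad a_k\geq0 .
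\end{equation}
Here $D$ is the closure of a general hyperplane section of $U$, and the $D_k$ are prime divisors in $\widetilde B$. We have $\gamma HD_k=0$ for each $k$. Since $\gamma H^2=0$ and $HE=0$, it follows that $\gamma HD=0$ in $H^*(\tX)$.

Let $\nu:D'\to D$ be a resolution that is an isomorphism over $D\cap U$. We claim that $\nu^*(\gamma H)=0$. By Poincar\'e duality it suffices to show that this class pairs to zero with every $\beta\in H^{2p-2}(D')$. It vanishes on $\nu^{-1}(\widetilde B)$, so it comes from a compactly supported class on $D\cap U$. The pairing thus depends only on $\beta|_{D\cap U}$. By (C), restriction $H^{2p-2}(U)\to H^{2p-2}(D\cap U)$ is an isomorphism of mixed Hodge structures. By the last part of (A), the class $\beta|_{D\cap U}$ is therefore the restriction of some $\beta_0\in H^{2p-2}(\tX)$. So the pairing equals $\gamma HD\beta_0=0$, which proves the claim.

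Lemma~\ref{sign} now applies to every term on the right side of (\ref{divisor}), and gives $(-1)^p\gamma^2(eH-mE)\geq0$. But by Lemma~\ref{V} this number equals $(e-md/2)\,q(\gamma,\gamma)$, which is negative.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{common}]
The quadrics $Q_x$ have no odd homology, so the map
\begin{equation}\label{onto}
H^{2p}(\tX)\cong H_{2p+2}(\tX)\longrightarrow H_{2p+2}(X)
\end{equation}
is surjective. It sends $i^*H^{2p}(M)$ to the line spanned by a linear section. The hypothesis says that $\dim H_{2p+2}(X)>1$, so $V\neq0$. The component $P$ given by Theorem~\ref{base} has dimension at least $p+1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{small}]
Let $Z\subset X$ be irreducible of dimension $w+1$. We must show that $Z\not\subset B$. By Lemma~\ref{degree}, a general projection $\pi$ to $\P^{w+2}$ maps $Z$ onto an irreducible hypersurface $g=0$ of degree at least $d$. We may assume that $\pi$ is defined on $\Gamma$.

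For large $m$ there is an integer $e<md/4$ with
$$
\binom{e+w+2}{w+2}>N\binom{m+w+1}{w+2}.
$$
Thus some nonzero form $F$ of degree $e$ on $\P^{w+2}$ has multiplicity at least $m$ at each point of $\pi(\Gamma)$. Regard $F$ and $g$ as elements of $S$, and write $F=g^sF_0$ with $g\nmid F_0$. Note that $sd\leq e$.

Choose partial derivatives $g'$ of $g$ and $f'$ of $f$ that do not vanish on $Z$. At each node, $g'f'$ has multiplicity at least that of $g$. Hence $G=F_0(g'f')^s$ lies in $I_\Gamma^{(m)}$. It does not vanish on $Z$, and its degree is $e+s(d-2)\leq2e<md/2$. This proves the first assertion.

For the second, the same count in $\P^{2p+2}$ gives a nonzero $F\in I_\Gamma^{(m)}$ of degree $e<md/2$. Write $F=f^sF_0$ with $f\nmid F_0$. Then $0\leq\deg F_0<(m-2s)d/2$ and $F_0\in I_\Gamma^{(m-2s)}$, so $B\neq X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nodal}]
Under either hypothesis, Proposition~\ref{small} gives $\dim B\leq p+2$. Let $0\neq\gamma\in V$. By Theorem~\ref{base}, the Hodge class $\gamma H$ has nonzero pullback to a smooth projective variety $P'$ of dimension $p+1$ or $p+2$.

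In the first case this pullback has nonzero degree. In the second it pairs nontrivially with a Hodge class in $H^2(P')$, because Poincar\'e duality is perfect on Hodge classes. That class is algebraic by the $(1,1)$-theorem. In both cases there is a $(p+1)$-cycle $Z$ on $\tX$ with $\gamma HZ\neq0$.

Let $\gamma_Z$ be the component of the class of $Z$ in $V$. It is algebraic, since all classes on $M$ are. By the projection formula $\gamma H$ is orthogonal to $i^*H^{2p}(M)$, so $q(\gamma,\gamma_Z)\neq0$. Thus no nonzero element of $V$ is orthogonal to all the algebraic classes in $V$, and so all of $V$ is algebraic.

By Lemma~\ref{V}, the groups $H^{2j}(\tX)$ are algebraic for $j\leq p$. By the hard Lefschetz theorem they are algebraic for all $j$. The assertion about $H_{2p+2}(X)$ follows from (\ref{onto}), and the count of syzygies then follows from Dimca's formula.
\end{proof}

\section{Hodge Loci of Smooth Hypersurfaces}

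In this section $p\geq2$ and $r=2p+1$. Let $Y_f\subset\P^r$ be the hypersurface $f=0$. Fix $f_0\in S_d$ with $Y_{f_0}$ smooth, and a primitive Hodge class $\gamma\in H^{2p}(Y_{f_0})$. Parallel transport gives classes $\gamma_f$ for $f$ in a small ball around $f_0$. The Hodge locus is the analytic subset of this ball where $\gamma_f$ has type $(p,p)$. We do not assume that it is reduced in its natural scheme structure. Set
$$
\epsilon_p=\frac1{r!\,\bigl(2p(r+1)(r+2)\bigr)^r}.
$$
Theorem~\ref{smooth} will follow from the case $w=p+1$ of a more precise statement:

\begin{theorem}\label{support}
Let $p\leq w\leq2p-1$ and $d\geq2p(r+2)$. Let $T$ be an irreducible component of the Hodge locus, of codimension $c\leq\epsilon_pd^{w+2}$. For all $f$ in a nonempty open subset of $T$, the class $\gamma_f$ is supported, up to a multiple of $H^p$, on a complete intersection of dimension $w$ in $Y_f$.
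\end{theorem}

We describe the Hodge locus by periods. Let $\Omega=\sum_i(-1)^ix_i\,dx_0\wedge\dots\wedge\widehat{dx_i}\wedge\dots\wedge dx_r$, and let $\tau$ be the tube over a cycle dual to $\gamma$. After shrinking the ball, $\tau$ misses $Y_f$ for every $f$ in it. For $Q\in S_{md-r-1}$, put
$$
\lambda_m(Q)=\int_\tau\frac{Q\,\Omega}{f^m}.
$$
This is a holomorphic function of $f$. By Griffiths~\cite{Griffiths}, the residues of the forms $Q\Omega/f^m$ span $F^{r-m}$ of the primitive cohomology. Hence $\gamma_f$ is a Hodge class exactly when $\lambda_p=0$ at $f$. For a homogeneous ideal $\a$, we write $\lambda_m(\a)=0$ if $\lambda_m$ vanishes on $\a_{md-r-1}$.

Choose a polydisc $T_0\subset T$, open in the smooth part of the Hodge locus, with coordinates $t_i$. Let $\KK$ be the fraction field of the ring of holomorphic functions on $T_0$, and let $S_\KK=S\otimes\KK$. We regard $f$ as an element of $S_\KK$ and $\lambda_m$ as a $\KK$-linear functional. Writing $\partial_i=\partial/\partial t_i$, which acts on coefficients, we have
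\begin{equation}\label{derivative}
\lambda_p=0,\qquad
\partial_i\bigl(\lambda_m(Q)\bigr)=\lambda_m(\partial_iQ)-m\,\lambda_{m+1}(Q\,\partial_if).
\end{equation}

The proof of Theorem~\ref{support} has an algebraic part and a topological part. The second is a variant of the monodromy theorems of Otwinowska and Saito~\cite{OS}.

\begin{proposition}\label{algebra}
Suppose that $d\geq r+1$ and $1\leq a\leq d/(2r+4)$. Let $L$ be a $\KK$-vector space of forms of degree $a$ with $\dim L>(r+1)^rc$. There is a product $R$ of $r+2$ nonzero elements of $L$ such that
$$
\lambda_{p+j}(R^jS_\KK)=0\quad\text{for all }j\geq0 .
$$
\end{proposition}

\begin{proposition}\label{monodromy}
Let $Y_f$ be smooth of degree $d\geq r+1$. Let $\a\neq0$ be an ideal of $S$ generated by $p$-th powers of forms, the powers having degree at most $d-3$, and let $Z$ be its zero set. If a class $\gamma\in H^{2p}(Y_f)$ is a Hodge class on $Y_{f+A}$ for all small $A\in\a_d$, then $\gamma$ is supported on $Y_f\cap Z$ up to a multiple of $H^p$.
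\end{proposition}

We turn to the proofs.

\begin{proof}[Proof of Proposition~\ref{algebra}]
Let $K\subset S_\KK$ be the ideal generated by the forms $\partial_if$. They span the tangent space to $T_0$, so $\dim(S_\KK/K)_d=c$. We first show that
\begin{equation}\label{hilbert}
\dim(S_\KK/K)_t\leq(r+1)^rc\ \text{ for }t\geq d,\qquad (S_\KK/K)_t=0\ \text{ for }t>(r+1)(d-2).
\end{equation}
The Hodge locus is preserved by linear changes of coordinates near the identity, so $K$ contains every $x_k\,\partial f/\partial x_l$. Thus in degrees at least $d$ it contains the Jacobian ideal, a complete intersection with socle degree $(r+1)(d-2)$. This gives the vanishing.

For the bound, let $h$ be the Hilbert function of $S_\KK/K$, and pass to an initial ideal. Let each standard monomial $u$ of degree $t+1$ give weight $\deg_{x_k}u$ to the standard monomial $u/x_k$. Each $u$ gives away $t+1$, and each monomial of degree $t$ receives at most $t+r+1$. Hence $(t+1)h(t+1)\leq(t+r+1)h(t)$. For $d\leq t\leq(r+1)d$ it follows that
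$$
h(t)\leq c\prod_{k=1}^r\frac{t+k}{d+k}\leq(r+1)^rc .
$$

We now construct nonzero $g_1,\dots,g_{r+2}\in L$, and put $g_j=1$ for $j>r+2$. With
$$
R_j=g_1\cdots g_j,\qquad G_j=R_1\cdots R_j,\qquad R_0=G_0=1,
$$
they will satisfy
\begin{equation}\label{induct}
\lambda_{p+j}(G_jS_\KK)=0 .
\end{equation}
This suffices, because $G_j$ divides $R^j$ for $R=R_{r+2}$.

For $j=0$, equation (\ref{induct}) says that $\lambda_p=0$. Assume it for some $j\geq0$. We have
$$
G_j=\prod_{l\leq j}g_l^{\,j-l+1},\qquad G_jR_j=\prod_{l\leq j}g_l^{\,j-l+2}.
$$
So for any form $Q$, both $G_jR_jQ$ and $\partial_i(G_jR_jQ)$ are divisible by $G_j$. From (\ref{derivative}) and (\ref{induct}) we obtain $\lambda_{p+j+1}(G_jR_jQ\,\partial_if)=0$. In other words, the functional
$$
\mu(Q)=\lambda_{p+j+1}(G_jR_jQ)
$$
vanishes on $K$. It is defined on the forms of a single degree $t$. Since $\deg R_l\leq d/2$ for all $l$,
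$$
t=(p+j+1)d-r-1-\deg(G_jR_j)\geq\Bigl(p+\frac{j+1}2\Bigr)d-r-1 .
$$

If $j+1>r+2$, then $t\geq(r+1)(d-1)$, and $\mu=0$ by (\ref{hilbert}). If $j+1\leq r+2$, we use that $t-a\geq2d-r-1\geq d$. The map sending $g\in L$ to the functional $Q\mapsto\mu(gQ)$ takes values in the dual of $(S_\KK/K)_{t-a}$. By (\ref{hilbert}) and the hypothesis on $\dim L$, its kernel contains a nonzero element $g_{j+1}$.

In both cases $\mu$ vanishes on the multiples of $g_{j+1}$. Since $G_{j+1}=G_jR_jg_{j+1}$, this is (\ref{induct}) for $j+1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{monodromy}]
Consider the affine space $\AA=f+\a_d$, and let $\Delta\subset\AA$ be the set of singular members. Every member has the same $1$-jet as $f$ at each point of $Z$, so no member is singular at a point of $Z$.

Given two points outside $Z$, some form in $\a_{d-3}$ vanishes at neither. Multiplying it by cubics, we see that $\a_d$ realizes arbitrary $2$-jets at one such point and arbitrary $1$-jets at two. Hence, outside a subset of codimension $2$ in $\AA$, a singular member has just one singular point, and that point is a node. The group $\pi_1(\AA\setminus\Delta,f)$ is generated by loops around such members.

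We claim that $\gamma$ is monodromy invariant. A Hodge class is orthogonal to the holomorphic forms $\Res(Q\Omega/F)$ on $Y_F$, where $Q\in S_{d-r-1}$. By analytic continuation, every parallel transport of $\gamma$ over $\AA\setminus\Delta$ is orthogonal to these forms.

Let $F_0\in\Delta$ have a single node $x$. Choose $A\in\a_d$ and $Q\in S_{d-r-1}$ not vanishing at $x$, and put $F_t=F_0-tA$. Let $\gamma'$ be a transport of $\gamma$ to $Y_{F_t}$ for small $t\neq0$, and let $\delta$ be the vanishing cycle. Going around $t=0$ changes $\gamma'$ by $\pm\langle\gamma',\delta\rangle\delta$. Hence
$$
\langle\gamma',\delta\rangle\int_\delta\Res(Q\Omega/F_t)=0 .
$$
In Morse coordinates for $F_0/A$ at $x$, the cycle $\delta$ is the real sphere $\sum z_k^2=t$. The integral is then $t^{p-1/2}(C+O(t))$ with $C\neq0$. So $\langle\gamma',\delta\rangle=0$, which proves the claim.

The total space ${\mathcal Y}=\{(x,F)\in\P^r\times\AA\mid F(x)=0\}$ is smooth. Indeed, the fibers are smooth at points over $Z$, and the part ${\mathcal Y}^0$ over $\P^r\setminus Z$ is a bundle of affine spaces. By (B), the class $\gamma$ is the restriction of a class $\xi$ on a smooth compactification of $\mathcal Y$. The restriction of $\xi$ to ${\mathcal Y}^0$ lies in
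$$
W_{2p}H^{2p}({\mathcal Y}^0)\cong W_{2p}H^{2p}(\P^r\setminus Z),
$$
which is spanned by $H^p$ according to (A). Thus $\gamma$ agrees with a multiple of $H^p$ on $Y_f\setminus Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{support}]
Put $a=\lfloor d/(2p(r+2))\rfloor\geq1$ and $s=2p-w\leq p$. Since $w+2\leq r$, the hypothesis on $c$ gives
\begin{equation}\label{room}
\binom{a+w+2}{w+2}>\frac{(a+1)^{w+2}}{r!}\geq\frac{d^{w+2}}{r!\,(2p(r+2))^r}\geq(r+1)^rc .
\end{equation}

We construct forms $R_1,\dots,R_s\in S_\KK$ of degree $(r+2)a$, each satisfying the conclusion of Proposition~\ref{algebra}, such that $f,R_1,\dots,R_s$ is a regular sequence. Suppose that $R_1,\dots,R_k$ have been chosen, with $k<s$. Over $\overline\KK$, each component of $V(f,R_1,\dots,R_k)$ contains an irreducible subvariety of dimension $w+1$. Such a subvariety has codimension less than $p$ in $Y_f$.

By Lemma~\ref{degree}, if $y_0,\dots,y_{w+2}$ are general linear forms over $\KK$, then no nonzero element of $L=\KK[y_0,\dots,y_{w+2}]_a$ vanishes on any of these components. By (\ref{room}), Proposition~\ref{algebra} applies to $L$. The resulting product $R_{k+1}$ vanishes on no component, as required.

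Clear denominators in the $R_k$. The resultant of $f,R_1,\dots,R_s$ and $w+1$ general linear forms is a nonzero element of $\KK$. So at every point $f$ of a dense open subset of $T_0$, the $R_k$ specialize to forms that cut out a complete intersection of dimension $w$ in $Y_f$. Fix such a point, and let $\a=(R_1^p,\dots,R_s^p)\subset S$. These generators have degree at most $d/2\leq d-3$.

Because $s\leq p$, we have $\a^j\subset(R_1^j,\dots,R_s^j)$. Therefore $\lambda_{p+j}(\a^j)=0$ at $f$ for all $j\geq0$. For small $A\in\a_d$ and any $Q\in S_{pd-r-1}$, it follows that
$$
\int_\tau\frac{Q\,\Omega}{(f+A)^p}=\sum_{j\geq0}\binom{-p}{j}\lambda_{p+j}(A^jQ)=0 .
$$
Thus $\gamma_f$ remains a Hodge class on $Y_{f+A}$, and Proposition~\ref{monodromy} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{smooth}]
We may assume that $\gamma$ is primitive. If $d<2p(r+2)$, the hypothesis forces codimension zero. Then $\gamma=0$ by the Noether--Lefschetz theorem, unless $Y$ is a quadric, whose cohomology is algebraic.

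Otherwise apply Theorem~\ref{support} with $w=p+1$ to the given component $T$. For $f$ in a nonempty open subset of $T$, the class $\gamma_f$, corrected by a multiple of $H^p$, is by (A) a Gysin image from $H^2$ of a smooth projective scheme of pure dimension $p+1$. Polarizable Hodge structures are semisimple, so it is the image of a Hodge class. By the $(1,1)$-theorem, $\gamma_f$ is algebraic.

Finally, since relative Hilbert schemes are proper, the set where $\gamma_f$ is algebraic is a countable union of closed analytic subsets of the ball. By Baire's theorem one of them contains an open subset of $T$. It therefore contains $T$, and in particular the equation of $Y$.
\end{proof}

\section{The Highest Syzygies on a Nodal Threefold}

For a plane curve, Theorem~\ref{curves} bounds the number of highest syzygies by $d-1$. For a nodal threefold in $\P^4$, restriction to a hyperplane section gives a bound of order $d^3$. The method of Section~\ref{symbolic} lowers this to $d^2$ when $N$ is at most a fixed fraction, less than one, of $d^4/16$.

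\begin{proposition}\label{threefold}
Let $X\subset\P^4$ be a nodal hypersurface of degree $d$ with $0<N<d^4/16$ nodes. Then
$$
\dim H_4(X)-1\leq\frac{(d-1)^2}{(d^4/16N)^{1/3}-1}.
$$
In particular, $\dim H_4(X)-1\leq(d-1)^2$ if $N\leq d^4/128$.
\end{proposition}

\begin{proof}
Use the notation of Section~\ref{symbolic} with $p=1$. By (\ref{onto}) it suffices to bound $\rho=\dim V$. Let $\gamma_1,\dots,\gamma_\rho$ be a $q$-orthonormal basis of $V\otimes{\mathbb R}$, and put $\Theta=\sum\gamma_k^2$. By Lemmas~\ref{V} and \ref{sign},
$$
\Theta H=-\rho,\qquad\Theta E=-\rho d/2,\qquad\Theta Q_x\leq0 .
$$

Let $P\subset\tX$ be the strict transform of an irreducible surface of degree $e$, and let $\gamma_P$ be the component of its class in $V$. The Hodge index theorem on a resolution of $P$ gives $\gamma_k^2P\leq(\gamma_kHP)^2/e$. Summing over $k$, we get $\Theta P\leq q(\gamma_P,\gamma_P)/e$.

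A general hyperplane section of $X$ meets $P$ in an integral curve $C$. By adjunction on that section,
$$
q(\gamma_P,\gamma_P)=e^2/d-C^2\leq e^2/d+(d-4)e+2 .
$$
Hence $\Theta P\leq e/d+d-2\leq e(d-1)^2/d$.

The space $H^0({\mathcal O}_X(t))$ has dimension asymptotic to $dt^3/6$, and vanishing to order $m$ at a node of $X$ imposes asymptotically $m^3/3$ conditions. So $tH-mE$ is effective for ratios $m/t$ arbitrarily close to $(d/2N)^{1/3}$. The nonexceptional components of such a divisor have total degree $td$. Intersecting with $\Theta$ gives $\rho(md/2-t)\leq t(d-1)^2$, and we pass to the limit.
\end{proof}

\section{Examples}

The first example shows where the method of Section~\ref{symbolic} stops. The other two illustrate the orders of magnitude in Theorem~\ref{smooth} and Proposition~\ref{threefold}.

\begin{example}
Let $f=\sum_{k=0}^pg_kh_k$ in $\P^{2p+2}$, with $g_k$ and $h_k$ general of degrees $a_k\leq d/2$ and $d-a_k$. The nodes form the complete intersection of all the $g_k$ and $h_k$. Thus $N=\prod a_k(d-a_k)$, and the Koszul complex gives one last syzygy, of degree $(p+1)d$.

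If every $a_k<d/2$, then Corollary~\ref{common} shows that $B=V(g_0,\dots,g_p)$. If every $a_k=d/2$, then $N=(d/2)^{2p+2}$. In that case $I_\Gamma^{(m)}=I_\Gamma^m$ has no nonzero forms of degree less than $md/2$, so $B=X$. The second bound in Proposition~\ref{small} is therefore sharp.
\end{example}

\begin{example}
Let $f=g_0h_0+g_1h_1+g_2h_2$ in $\P^5$, with general forms $g_k$ of degree $a\leq d/4$ and $h_k$ of degree $d-a$. The Hodge locus of the surface $V(g_0,g_1,g_2)$ has codimension $\dim(S/(g_k,h_k)_k)_d$; see~\cite{K3}. This is of order $a^3d^2$. So there are Hodge loci of every order between $d^2$ and $d^5$, and Theorem~\ref{smooth} reaches those with $a$ up to a fixed fraction of $d$.
\end{example}

\begin{example}
Let $f=l_1\cdots l_ag-m_1\cdots m_ah$ in $\P^4$, where $a=\lfloor d/12\rfloor$, the $l_j$ and $m_k$ are general linear forms, and $g,h$ are general of degree $d-a$. The singularities are nodes, with $(d-1)^2$ of them on each of the planes $l_j=m_k=0$ and none elsewhere. Thus $N\leq d^4/144$.

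A node with $l_j=m_k=g=h=0$ lies on just one of these planes, and no nonzero multiple of that plane is Cartier there. The $a^2$ planes are therefore independent modulo Cartier divisors, so the order $d^2$ in Proposition~\ref{threefold} cannot be lowered.
\end{example}

\section{Other results on cycles in hypersurfaces}\label{other}

Apart from the work of Dimca, Schoen and Otwinowska cited above, the closest results that we know are the following.

\begin{itemize}
\item Cheltsov~\cite{Cheltsov} proved that a nodal threefold in $\P^4$ with fewer than $(d-1)^2$ nodes is factorial. Kloosterman~\cite{K2} proved, for $d\geq7$, the conjecture of Ciliberto and Di Gennaro that a nonfactorial one with at most $2(d-1)(d-2)$ nodes contains a plane or a quadric. These results identify the cycle exactly, in a range of order $d^2$.

\item Green~\cite{Green} and Voisin~\cite{Voisin} determined the components of smallest codimension of the Noether--Lefschetz locus of surfaces in $\P^3$. Their use of Gorenstein quotients of the Jacobian ring underlies \cite{O1,O2} and Proposition~\ref{algebra}.

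\item Conte and Murre~\cite{CM} proved the Hodge conjecture for uniruled fourfolds. These include the smooth hypersurfaces of degree at most $5$ in $\P^5$.

\item Thomas~\cite{Thomas} showed that the Hodge conjecture in general is equivalent to a statement about the existence of nodal hypersurface sections that carry a given class. Theorem~\ref{nodal} starts from the nodes and produces the cycle.
\end{itemize}

\end{document}
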